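\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathcal P}
\newcommand{\EE}{\mathcal E}
\newcommand{\OO}{\mathcal O}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}

\begin{document}
\title[Weyl's law on Kleinian packings]{Weyl's law, remainder estimates and equidistribution for Laplacians on Kleinian sphere packings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Weyl's law for the Teplyaev--Kajino Laplacian on every geometrically finite Kleinian circle packing, and for its analogue on sphere packings of any dimension. Cusps of all ranks are allowed. The remainder saves a power of the main term, which appears to be new even for the Apollonian gasket. We also show that the eigenfunctions equidistribute, on average, with respect to the Patterson--Sullivan measure.
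\end{abstract}
\maketitle

\section{Introduction}

In this paper, we determine the asymptotic distribution of the eigenvalues of the natural Laplacian on a Kleinian sphere packing. This operator was introduced by Teplyaev \cite{Tep} for the Apollonian gasket. Kajino \cite{K1,K2} found a formula for it which makes sense on other circle packings, and established Weyl's law for certain explicit families. As far as we know, the problem has remained open for general geometrically finite groups, and no power-saving remainder was known in any example.

We solve the problem in every dimension. The energy is not M\"obius invariant, but it is almost invariant under small M\"obius maps, except near spheres which are large compared with the wavelength. The dimension of the packing is strictly greater than the dimension of its spheres, and this gap makes the exceptional region negligible. Away from it, we express the eigenvalue count as the average of a single function over an expanding horosphere.

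\medskip\noindent
{\bf General results:} Let $n\ge2$. A \emph{packing} $\PP$ is a family of at least three disjoint open round balls in $\widehat\R^n=\R^n\cup\{\infty\}$. The complement of their union is the \emph{residual set} $\Lambda$. The \emph{spheres of $\PP$} are the boundaries of its balls. We write $r_C$ for the Euclidean radius of a sphere $C$, with $r_C=\infty$ if $\infty\in C$.

We call $\PP$ \emph{Kleinian} if $\Lambda$ is the limit set of a geometrically finite group $\Gamma$ of M\"obius transformations. In this case, $\delta$ denotes the Hausdorff dimension of $\Lambda$, and $\omega$ denotes the Patterson--Sullivan measure in the Euclidean metric. Up to scale, $\omega$ is the unique non-atomic Radon measure on $\Lambda\cap\R^n$ which is conformal of dimension $\delta$, that is,
$$\omega(\gamma E)=\int_E|\gamma'|^\delta\,d\omega\qquad(\gamma\in\Gamma).$$
If $n=2$ and $\Gamma$ has no cusp of rank two, then $\omega$ is a multiple of the Hausdorff measure $\mathcal H^\delta$ on $\Lambda$, see \cite{S2}.

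An open set $U\subset\R^n$ is \emph{admissible} if it is bounded and no sphere of $\PP$ through $\infty$ meets $\overline U$. Let $\sigma_C$ and $\nabla_C$ be the surface measure and the tangential gradient of $C$. On $U$ we consider the measure and the energy
$$m=\sum_C r_C\,\sigma_C\qquad\text{and}\qquad \EE(u)=\sum_C r_C\int_C|\nabla_Cu|^2\,d\sigma_C,$$
where $C$ runs over the spheres meeting $U$, and $u$ lies in the space $\Lip_c(U)$ of compactly supported Lipschitz functions. For $n=2$ this is Kajino's definition. The closure of $\EE$ in $L^2(U,m)$ defines a self-adjoint operator $H_U\geq 0$, the \emph{Dirichlet Laplacian} of $\Lambda\cap U$. We will see that its spectrum is discrete. Let $N_U(\lambda)$ be the number of eigenvalues less than $\lambda$, counted with multiplicity.

\begin{thmx}[Weyl's law]\label{A}
If $\PP$ is a Kleinian packing, then there is a constant $c\in(0,\infty)$ such that
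$$\lim_{\lambda\to\infty}\lambda^{-\delta/2}N_U(\lambda)=c\,\omega(U)$$
for every admissible $U$ with $\omega(\partial U)=0$. The constant is unchanged if, for an orientation-preserving M\"obius map $g$, we replace $\PP$ by $g\PP$ and $\omega$ by the measure $gE\mapsto\int_E|g'|^\delta d\omega$.
\end{thmx}

Let $\partial_\tau U$ be the closed $\tau$-neighborhood of $\partial U$.

\begin{thmx}[Remainder]\label{B}
If $\PP$ is a Kleinian packing, then there is $\kappa>0$ such that, for every admissible $U$,
$$\lambda^{-\delta/2}N_U(\lambda)=c\,\omega(U)+O_U\Big(\lambda^{-\kappa}+\omega\big(\partial_{\lambda^{-\kappa}}U\big)\Big)\qquad\text{as }\lambda\to\infty.$$
\end{thmx}

The measure $m$ lives on countably many spheres. Nevertheless, the eigenfunctions detect the fractal measure $\omega$.

\begin{thmx}[Equidistribution]\label{C}
Suppose that $\PP$ is a Kleinian packing and that $U$ is admissible with $\omega(\partial U)=0$. Let $(u_j)$ be an orthonormal basis of eigenfunctions of $H_U$, with eigenvalues $(\lambda_j)$. If $f$ is continuous on $\overline U$, then
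$$\lim_{\lambda\to\infty}\lambda^{-\delta/2}\sum_{\lambda_j<\lambda}\int f|u_j|^2\,dm=c\int_Uf\,d\omega.$$
\end{thmx}

\medskip\noindent
{\bf Applications to bounded packings and gaskets:} If $\infty\notin\Lambda$ and $U\supset\Lambda$, then $H_U$ is the Laplacian of the entire packing, with no boundary condition.

\begin{cor}\label{whole}
Suppose that $\PP$ is a Kleinian packing with $\infty\notin\Lambda$. There is $\eta>0$ such that the eigenvalue counting function of the entire packing satisfies
$$N(\lambda)=c\,\omega(\Lambda)\lambda^{\delta/2}+O(\lambda^{\delta/2-\eta}).$$
The function $\zeta(w)=\sum_{\lambda_j>0}\lambda_j^{-w}$ extends meromorphically to $\operatorname{Re}w>\delta/2-\eta$. Its only pole there is a simple pole at $\delta/2$, with residue $c\,\omega(\Lambda)\delta/2$.
\end{cor}

This applies to all bounded crystallographic packings in the sense of \cite{KN}, and to all bounded round Sierpi\'nski carpets which are limit sets of geometrically finite groups. In the classical case we obtain the following refinement of Kajino's theorem.

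\begin{cor}\label{apollo}
There are constants $c_0,\eta>0$ with the following property. If $K$ is the Apollonian gasket in the curvilinear triangle between three externally tangent discs, with Dirichlet conditions at the three vertices, then
$$N(\lambda)=c_0\,\mathcal H^\delta(K)\lambda^{\delta/2}+O_K(\lambda^{\delta/2-\eta}).$$
\end{cor}

We do not compute $c$, and we make no attempt to optimize the exponents.

\medskip\noindent
{\bf Historical remarks:} Kigami and Lapidus \cite{KL} used the renewal theorem to count eigenvalues on finitely ramified self-similar sets. There the normalized counting function may oscillate, as it does on the standard Sierpi\'nski gasket \cite{FS}.

The closest work to ours is Kajino's \cite{K1,K2}. He obtained the asymptotic formula of Theorem \ref{A} for Apollonian gaskets, and for the round Sierpi\'nski carpets attached to a particular family of reflection groups. He has also announced it for certain double cusp groups. His method applies Kesten's renewal theorem \cite{Kes} to an explicit decomposition of the limit set into cells. We need no such decomposition. We do borrow from him the idea of comparing $\EE$ with a Euclidean Dirichlet integral by extending functions into the balls, which enters Proposition \ref{universal}.

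The parallel problem of counting the circles themselves was solved by Kontorovich--Oh \cite{KO} and Oh--Shah \cite{OS}, with effective versions due to Lee--Oh \cite{LO} and Mohammadi--Oh \cite{MO}. Like these authors, we use the asymptotics of matrix coefficients, together with the thickening argument of Margulis and Eskin--McMullen \cite{EM}. The main deep input is the theorem of Mohammadi--Oh and Edwards--Oh \cite{EO} stated as Theorem \ref{mixing}. The localization identity in Lemma \ref{basic} is the IMS formula \cite[Section 3.1]{CFKS}, and Section 6 follows a standard variational argument from semiclassical analysis.

\medskip\noindent
{\bf Outline of paper:} Section 2 collects what we need from hyperbolic geometry. Section 3 localizes the counting function to small cubes and bounds the contribution of each cube. Section 4 treats averages over horospheres and estimates the region near large spheres. We prove Theorems \ref{A} and \ref{B} in Section 5, Theorem \ref{C} in Section 6, and the corollaries in Section 7.

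\section{Background from hyperbolic geometry}

In this section, we fix notation and state the results about geometrically finite groups which we will use.

Let $G$ be the group of orientation-preserving M\"obius transformations of $\widehat\R^n$. It acts on the upper half-space $\mathbb H^{n+1}$, with basepoint $o=(0,1)$. Put
$$n_z(x)=x+z,\qquad a_s(x)=sx,\qquad n_w^-=\iota n_w\iota,\quad\text{where }\iota(x)=x/|x|^2,$$
and let $M=\mathrm{SO}(n)$. The stabilizer $P$ of $0$ consists of the elements $n^-_wa_tk$ with $k\in M$. We have
\begin{equation}\label{conj}
n_za_s(o)=(z,s)\qquad\text{and}\qquad a_s^{-1}n_w^-a_s=n^-_{sw}.
\end{equation}
In the coordinates $g=n_zp$, Haar measure on $G$ is $dz\,dp$, where $dp$ is a right Haar measure on $P$.

Give $G$ a Riemannian metric which is left-invariant and right $M$-invariant, and for which $g\mapsto g(o)$ is $1$-Lipschitz. Let $\OO_\epsilon$ be the open ball of radius $\epsilon$ about the identity. It is symmetric and is normalized by $M$. The Lie algebra of $G$ consists of polynomial vector fields of degree at most two. Hence, if $T\ge1$ and $\epsilon T^2$ is sufficiently small, then
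\begin{equation}\label{near}
|h(x)-x|\le C\epsilon T^2\quad\text{and}\quad\big|\log|h'(x)|\big|\le C\epsilon T\qquad(h\in\OO_\epsilon,\ |x|\le4T).
\end{equation}

Now let $\PP$ be a Kleinian packing. Geometric finiteness means that $\Gamma$ is finitely generated and discrete, and that the unit neighborhood of its convex core has finite volume, see \cite{Bow}. Passing to a subgroup of finite index does not change $\Lambda$, so we assume that $\Gamma$ is a torsion-free subgroup of $G$. The balls of $\PP$ are the components of $\widehat\R^n-\Lambda$, so $\Gamma$ preserves $\PP$. Let $X=\Gamma\backslash G$.

\begin{thm}[Sullivan \cite{S1,S2}, Tukia \cite{Tuk}]\label{ST}
The critical exponent of $\Gamma$ equals $\delta$, and $\delta<n$. The $\delta$-dimensional Hausdorff measure of $\Lambda$ in the spherical metric is finite.
\end{thm}

In particular, $\Lambda$ is Lebesgue null. The following gap is well known. We recall the argument, which is due to Wesler \cite{Wes}.

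\begin{lem}\label{gap}
We have $\delta>n-1$.
\end{lem}

\begin{proof}
We may assume that $\infty\notin\Lambda$. Two spheres of $\PP$ share at most one point. So, if $\delta\le n-1$, Theorem \ref{ST} gives $\sum_Cr_C^{n-1}<\infty$. Then almost every vertical line meets only finitely many spheres, meets $\Lambda$ in a null set, and avoids all points of tangency. Choose such a line through a bounded ball of $\PP$. Up to a null set, it is covered by finitely many intervals, each contained in a ball. It must therefore leave the bounded ball at a point of tangency, which is a contradiction.
\end{proof}

The \emph{height} of $\Gamma g\in X$ is the distance from $g(o)$ to the convex hull of $\Lambda$.

\begin{lem}\label{hull}
There are constants $C$ and $\rho_0$ such that:
\begin{enumerate}
\item for $\rho\ge1$, the set of points of $X$ of height at most $\rho$ has volume at most $Ce^{n\rho}$;
\item if a subset of $\widehat\R^n$ meets $B(z,t)$ and is not contained in $B(z,2t)$, then $(z,t)$ is within $\rho_0$ of its convex hull.
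\end{enumerate}
\end{lem}

\begin{proof}
Take a maximal $1$-separated subset $\{x_i\}$ of the convex core of $\Gamma\backslash\mathbb H^{n+1}$. The balls $B(x_i,\rho+1)$ cover the $\rho$-neighborhood of the core. By the Bishop--Gromov inequality, each has volume at most $Ce^{n\rho}\operatorname{vol}B(x_i,\frac12)$. The smaller balls are disjoint and lie in a set of finite volume, which proves (1).

For (2), rescale so that $(z,t)=o$. The pairs $(\xi,\xi')$ with $|\xi|\le1$ and $|\xi'|\ge2$ form a compact set of pairs of distinct points of $\widehat\R^n$. The geodesics joining them pass within a bounded distance of $o$.
\end{proof}

Let $m^+$ and $m^-$ be the two Burger--Roblin measures on $X$, see \cite{Rob,MO}. We need only the following two properties.
\begin{itemize}
\item The support of $m^-$ is $\{\Gamma g\mid g(\infty)\in\Lambda\}$.
\item In the coordinates $g=n_zp$, the lift of $m^+$ to $G$ is $\chi(p)\,d\omega(z)\,dp$, where $\chi$ is a fixed positive character of $P$.
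\end{itemize}
Let $\|\Phi\|_\ell$ be the sum of the $L^2(X)$-norms of the derivatives of $\Phi$, up to order $\ell$, along a basis of left-invariant vector fields.

\begin{thm}[Edwards--Oh \cite{EO}, see also Mohammadi--Oh \cite{MO}]\label{mixing}
Suppose that $\Gamma\subset G$ is torsion-free and geometrically finite, with $\delta>n/2$. With a suitable normalization of $m^-$, there are $\ell\in\mathbb N$ and $\eta_0>0$ such that
$$s^{\delta-n}\int_X\Phi(xa_s)\Psi(x)\,dx=m^-(\Phi)\,m^+(\Psi)+O\big(s^{\eta_0}\|\Phi\|_\ell\|\Psi\|_\ell\big)$$
for all $0<s\le1$ and all smooth, non-negative, right $M$-invariant functions $\Phi,\Psi$ of finite norm.
\end{thm}

The implied constant is independent of the supports, which need not be compact. Lemma \ref{gap} shows that the theorem applies to every Kleinian packing, since $n-1\ge n/2$.

\section{Localizing the counting function}

In this section, $\PP$ is any packing whose residual set is Lebesgue null. No group is involved.

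Let $U$ be admissible. Only finitely many spheres of radius at least $1$ meet $U$. For a bounded ball with boundary $C$, the mass $r_C\sigma_C(C)$ is $n$ times the volume of the ball. Hence $m(U)<\infty$, and $\EE$ is finite on $\Lip_c(U)$. The space $L^2(U,m)$ is the direct sum of the spaces $L^2(C\cap U,r_C\sigma_C)$, and $\EE$ is a restriction of the direct sum of their closed Dirichlet forms. Therefore $\EE$ is closable.

Write $\|u\|^2=\int u^2dm$, and let $N(\PP,U,\lambda)$ be the supremum of the dimensions of subspaces $V\subset\Lip_c(U)$ such that
$$\EE(u)<\lambda\|u\|^2\qquad\text{for all }u\in V-\{0\}.$$
By the min-max principle, this is the rank of the spectral projection of $H_U$ onto $[0,\lambda)$. It is non-decreasing in both $U$ and $\lambda$.

\begin{lem}\label{basic}
All open sets below are assumed to be admissible.
\begin{enumerate}
\item If $g$ is a similarity of ratio $s$, then $N(g\PP,gU,s^{-2}\lambda)=N(\PP,U,\lambda)$.
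\item If the sets $U_j\subset U$ are disjoint, then $\sum_jN(\PP,U_j,\lambda)\le N(\PP,U,\lambda)$.
\item Suppose that $\chi_j\in C_c^\infty(U_j)$ are finitely many functions with $\sum\chi_j^2=1$ and $\sum|\nabla\chi_j|^2\le E$ on $U$. Then $N(\PP,U,\lambda)\le\sum_jN(\PP,U\cap U_j,\lambda+E)$.
\item Suppose that $U$, and all the spheres meeting it, lie in a ball on which the M\"obius map $h$ satisfies $\big|\log|h'|\big|\le\epsilon$. Then $N(\PP,U,\lambda)\le N(h\PP,hU,e^{(2n+2)\epsilon}\lambda)$.
\end{enumerate}
\end{lem}

\begin{proof}
A similarity multiplies $\|u\|^2$ by $s^n$ and $\EE(u)$ by $s^{n-2}$, which gives (1). Both forms are additive on functions with disjoint supports, which gives (2).

For (3), we have almost everywhere on each sphere
$$\sum_j|\nabla_C(\chi_ju)|^2=|\nabla_Cu|^2+u^2\sum_j|\nabla_C\chi_j|^2.$$
So the map $u\mapsto(\chi_ju)_j$ preserves the norm and increases the energy by at most $E\|u\|^2$. Now apply the min-max principle to the direct sum of the operators $H_{U\cap U_j}$.

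For (4), comparing surface areas gives $e^{-\epsilon}\le r_{hC}/r_C\le e^\epsilon$ for each sphere $C$ meeting $U$. Passing from $u$ to $u\circ h^{-1}$ therefore multiplies $\|u\|^2$ by at least $e^{-n\epsilon}$, and $\EE(u)$ by at most $e^{(n+2)\epsilon}$.
\end{proof}

The next bound is uniform over all packings. This is the reason that cusps will need no separate treatment.

\begin{prop}\label{universal}
There is $C=C(n)$ such that, if $U\subset B(x_0,R)$ is admissible, $\lambda\ge R^{-2}$ and $\diam\Lambda\ge\lambda^{-1/2}$, then
$$N(\PP,U,\lambda)\le C(R^2\lambda)^{n/2}.$$
In particular, $H_U$ has discrete spectrum.
\end{prop}

\begin{proof}
Constants in this proof depend only on $n$. Let $\rho=c_1\lambda^{-1/2}$, where $c_1<1/2$ will be chosen at the end. Call a sphere meeting $U$ \emph{small} if its radius is at most $\rho$, and \emph{large} otherwise. Since $\diam\Lambda>2\rho$, a small sphere bounds a bounded ball of $\PP$. Write $\EE_C(u)$ for the term of $\EE(u)$ indexed by $C$.

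We first define a linear extension operator. Given $u\in\Lip_c(U)$, let $\tilde u=u$ on $\Lambda$, and define $\tilde u$ on a ball $D\in\PP$ with boundary $C$ as follows.
\begin{itemize}
\item If $C$ misses $U$, then $\tilde u=0$.
\item If $C$ is small, $D=B(y,r)$, and $\bar u$ is the mean of $u$ on $C$, then
$$\tilde u(y+t\theta)=\bar u+\tfrac tr\big(u(y+r\theta)-\bar u\big)\qquad(|\theta|=1,\ 0\le t\le r).$$
\item If $C$ is large and $\pi_C$ is the nearest point projection to $C$, then
$$\tilde u(x)=\big(1-2\dist(x,C)/\rho\big)_+\,u(\pi_Cx).$$
\end{itemize}
These extensions agree with $u$ on the spheres and have uniformly bounded gradients. Splitting a segment at its first and last points in $\Lambda$ shows that $\tilde u$ is Lipschitz on $\R^n$. It is supported in $B(x_0,2R)$.

If $C$ is small, then the mean of $\tilde u$ on $D$ is $\bar u$. The Poincar\'e inequality on $C$ gives
\begin{equation}\label{small}
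\int_D|\nabla\tilde u|^2\lesssim\EE_C(u)\qquad\text{and}\qquad r_C\int_Cu^2\,d\sigma_C\lesssim\int_D\tilde u^2+\rho^2\EE_C(u).
\end{equation}

For each large $C$, choose a maximal $\rho$-separated subset of $C\cap U$. The caps $C\cap B(x,\rho)$ about its points cover $C\cap U$ with bounded overlap. Move each center $x$ a distance $\rho/2$ into $D$ along the normal, and take the ball of radius $\rho/8$ about the new point. As $x$ and $C$ vary, these balls are disjoint and lie in $B(x_0,2R)$. Hence there are $O((R/\rho)^n)$ caps in total.

Suppose that $u$ has mean zero on every cap. The Poincar\'e inequality on caps gives $\int_Cu^2\lesssim\rho^2\int_C|\nabla_Cu|^2$ for each large $C$. Since $\rho<r_C$, we obtain
\begin{equation}\label{large}
\int_D|\nabla\tilde u|^2\lesssim\rho\int_C\big(|\nabla_Cu|^2+\rho^{-2}u^2\big)d\sigma_C\lesssim\EE_C(u)\quad\text{and}\quad r_C\int_Cu^2d\sigma_C\lesssim\rho^2\EE_C(u).
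\end{equation}
As $\Lambda$ is null, (\ref{small}) and (\ref{large}) imply that $\int_{\R^n}|\nabla\tilde u|^2\lesssim\EE(u)$.

Suppose, in addition, that $\tilde u$ has mean zero on every cube of a grid of mesh $\rho$. This imposes $O((R/\rho)^n)$ further conditions, and gives $\int\tilde u^2\lesssim\rho^2\EE(u)$. Summing the second inequalities in (\ref{small}) and (\ref{large}), we find that $\|u\|^2\le C_1\rho^2\EE(u)$ on a subspace of codimension $O((R/\rho)^n)$. Choose $c_1$ with $C_1c_1^2\le1$. Then $\EE(u)\ge\lambda\|u\|^2$ on this subspace, and the result follows.
\end{proof}

Let $Q_L=(-L/2,L/2)^n$, and let $dk$ be the Haar probability measure on $M$. For a compactly supported function $\phi$ with values in $[0,1]$, put
$$\mathcal N(\phi,L,\lambda)=\int_{\R^n}\int_MN(\PP,z+kQ_L,\lambda)\,\phi(z)\,dk\,dz,$$
provided that all the cubes involved are admissible. Counting functions are Borel in such parameters, since a countable family of subspaces $V$ suffices in their definition. Cubes of essentially the same size now give bounds in both directions.

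\begin{lem}\label{cubes}
Let $U$ be admissible.
\begin{enumerate}
\item If $\phi$ vanishes within distance $nL$ of $\R^n-U$, then
$$L^{-n}\mathcal N(\phi,L,\lambda)\le N(\PP,U,\lambda).$$
\item If $\phi=1$ within distance $nL$ of $U$, and $0<b\le L/2$, then
$$N(\PP,U,\lambda-C_2b^{-2})\le(L-b)^{-n}\mathcal N(\phi,L,\lambda),$$
where $C_2$ depends only on $n$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), apply Lemma \ref{basic}(2) to the disjoint cubes $z+kQ_L$ with $z\in z_0+Lk\mathbb Z^n$ and $\phi(z)>0$. Then average over $k$, and over $z_0$ in a fundamental domain of the lattice.

For (2), use instead the centers $z\in z_0+(L-b)k\mathbb Z^n$. Adjacent cubes overlap in slabs of width $b$. Taking products of functions of one variable, we obtain $\chi_z\in C_c^\infty(z+kQ_L)$ with $\sum\chi_z^2=1$ and $\sum|\nabla\chi_z|^2\le C_2b^{-2}$. We have $\phi(z)=1$ whenever $z+kQ_L$ meets $U$. Apply Lemma \ref{basic}(3) and average as before.
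\end{proof}

\section{Averages over horospheres}

From now on $\PP$ is Kleinian. In this section, we adapt Theorem \ref{mixing} to functions which are merely bounded and measurable. The price is a small random perturbation of their argument. The letter $D$ will denote exponents which depend only on $\Gamma$, and which may change from line to line.

\begin{prop}\label{average}
Let $F:X\to[0,\infty)$ be a bounded, Borel, right $M$-invariant function which vanishes at heights greater than $\rho\ge1$. Let $0<\epsilon\le1$. There are a number $A=A(F,\epsilon)\in[0,\infty)$ and probability measures $\theta_s$ on $\OO_\epsilon$, for $0<s\le1$, with the following property. If $B\subset\R^n$ is a ball and $\phi\in C_c^\infty(B)$ is non-negative, then
$$s^{\delta-n}\iint F(n_za_sh)\,\phi(z)\,d\theta_s(h)\,dz=A\,\omega(\phi)+O_B\big(\epsilon^{-D}e^{n\rho}\|F\|_\infty\|\phi\|_{C^\ell}\,s^{\eta_0}\big).$$
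If $F=1$ on $\Gamma g_0\OO_\epsilon$ for some $g_0$ with $g_0(\infty)\in\Lambda$, then $A>0$.
\end{prop}

\begin{proof}
Choose a smooth probability density $\psi$ on $G$ which is supported in $\OO_{\epsilon/2}$, is invariant under conjugation by $M$, and has $C^\ell$-norm $O(\epsilon^{-D})$. Let
$$\Phi(x)=\int_GF(xh)\psi(h)\,dh.$$
Then $\Phi$ is smooth and right $M$-invariant, and it vanishes at heights greater than $\rho+1$. By Lemma \ref{hull}(1), $\|\Phi\|_\ell\lesssim\epsilon^{-D}e^{n\rho}\|F\|_\infty$.

Next choose a smooth, right $M$-invariant probability density $\varrho$ on $(P,dp)$, with $C^\ell$-norm $O(\epsilon^{-D})$. We take it to be supported on elements $n_w^-a_tk$ for which $|w|$ and $|\log t|$ are at most a small multiple of $\epsilon$. Let $\Psi$ be the function on $X$ obtained by summing the $\Gamma$-translates of the function $n_zp\mapsto\phi(z)\varrho(p)$. The latter is supported in a compact set depending only on $B$. Therefore
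$$\|\Psi\|_\ell\lesssim_B\epsilon^{-D}\|\phi\|_{C^\ell}\qquad\text{and}\qquad m^+(\Psi)=\omega(\phi)\int_P\varrho\chi\,dp.$$

Unfolding the integral, and using (\ref{conj}) and the $M$-invariance of $\Phi$, we get
$$\int_X\Phi(xa_s)\Psi(x)\,dx=\iint\Phi(n_za_s\,n^-_{sw}a_t)\,\phi(z)\varrho(p)\,dp\,dz,\qquad\text{where }p=n_w^-a_tk.$$
Let $\theta_s$ be the law of $n^-_{sw}a_th$, where $p$ and $h$ are independent with densities $\varrho$ and $\psi$. It is carried by $\OO_\epsilon$. The formula now follows from Theorem \ref{mixing}, with $A=m^-(\Phi)\int\varrho\chi\,dp$.

Under the last hypothesis, $\Phi=1$ on an open set which meets the support of $m^-$. So $A>0$.
\end{proof}

We now use the gap $\delta>n-1$ to show that few points are close to a large sphere. We write $|\cdot|$ for Lebesgue measure.

\begin{cor}\label{bigspheres}
Fix a ball $B\subset\R^n$. If $0<b\le t\le1$, then the set of points of $B$ within distance $b$ of a sphere of $\PP$ of radius at least $t$ has measure $O_B(b\,t^{n-1-\delta})$.
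\end{cor}

\begin{proof}
Suppose that $\dist(z,\Lambda)<t<\frac14\diam\Lambda$. By Lemma \ref{hull}(2), $\Gamma n_za_th$ has height at most $\rho_0+1$ for all $h\in\OO_1$. Apply Proposition \ref{average} to the indicator function of the set of points of height at most $\rho_0+1$. For any fixed ball $B'$ this gives
$$|\{z\in B'\mid\dist(z,\Lambda)<t\}|\lesssim t^{n-\delta}.$$
After enlarging the constant, this holds for all $t\le1$.

Consider a ball of $\PP$ whose boundary has radius at least $t$ and passes within distance $1$ of $B$. It contains a ball of radius $t/2$ which lies within distance $t$ of $\Lambda$ and within distance $2$ of $B$. These smaller balls are disjoint, so there are $O(t^{-\delta})$ such spheres.

The $b$-neighborhood of a sphere of radius $r\ge b$ meets $B$ in a set of measure $O(b\min\{r,1\}^{n-1})$. Grouping the radii dyadically, the total measure is at most a constant times
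$$b\sum_{j\ge0}(2^jt)^{n-1-\delta}.$$
The series converges by Lemma \ref{gap}.
\end{proof}

\section{Counting}

In this section, we prove Theorems \ref{A} and \ref{B}. For $g\in G$, write $\PP_g=g^{-1}\PP$ and $\Lambda_g=g^{-1}\Lambda$. These depend only on $\Gamma g$. Notice that $\PP_{n_za_s}=(\PP-z)/s$ is the packing seen from $z$ at scale $s$.

\subsection{The local counting function}
Let $R$ be large, and put
$$T=R^{2/(\delta-n+1)}\ge R^2\qquad\text{and}\qquad\epsilon=T^{-3}.$$
We say that $g$ is \emph{tame} if every sphere of $\PP_g$ which meets $B(0,nR)$ has radius at most $T$, and $\Lambda_g$ is not contained in $B(0,2nR)$. Define
$$F_R(\Gamma g)=\int_MN(\PP_g,kQ_R,1)\,dk\quad\text{if $g$ is tame},\qquad F_R(\Gamma g)=0\quad\text{otherwise}.$$
This function is right $M$-invariant. If $F_R(\Gamma g)\ne0$, then $\Lambda_g$ meets both $B(0,nR)$ and the complement of $B(0,2nR)$. Lemma \ref{hull}(2) then shows that $\Gamma g$ has height at most $\rho_0+\log(nR)$, and Proposition \ref{universal} shows that $F_R\lesssim R^n$.

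Apply Proposition \ref{average}, and let $c_R=R^{-n}A(F_R,\epsilon)$. Denoting the double integral there by $I(\phi,s)$, we have
\begin{equation}\label{I}
(sR)^{-n}I(\phi,s)=s^{-\delta}\Big(c_R\,\omega(\phi)+O\big(R^D\|\phi\|_{C^\ell}s^{\eta_0}\big)\Big).
\end{equation}

Fix an admissible set $U$. Implied constants may depend on $U$, but not on $R$, $s$ or $\phi$. At most two spheres of $\PP$ pass through $\infty$, so there is $\tau_0\in(0,1)$ such that the $2\tau_0$-neighborhood of $U$ is admissible.

\begin{lem}\label{compare}
Suppose that $\phi$ is smooth, takes values in $[0,1]$, and is supported within distance $\tau_0$ of $U$. If $R$ is large and $sT$ is sufficiently small, then
\begin{align}
I(\phi,s)&\le\mathcal N\big(\phi,\,s(R+1),\,(1+R^{-1})s^{-2}\big),\label{up}\\
\mathcal N\big(\phi,\,s(R-1),\,(1-R^{-1})s^{-2}\big)&\le I(\phi,s)+O(R^{n-1}s^{n-\delta}).\label{down}
\end{align}
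\end{lem}

\begin{proof}
Let $h\in\OO_\epsilon$ and $g=n_za_sh$, so that $h\PP_g=(\PP-z)/s$. By (\ref{near}), on $B(0,4T)$ the maps $h^{\pm1}$ move points by $O(T^{-1})$, and the logarithms of their derivatives are $O(T^{-2})$.

Suppose that $g$ is tame. Every sphere of $\PP_g$ meeting $kQ_R$ lies in $B(0,4T)$, and $h(kQ_R)\subset kQ_{R+1}$. Parts (4) and (1) of Lemma \ref{basic} give
$$N(\PP_g,kQ_R,1)\le N\big(\PP,\,z+kQ_{s(R+1)},\,(1+R^{-1})s^{-2}\big).$$
Integrating proves (\ref{up}), since $F_R$ vanishes on elements which are not tame.

Call $z$ \emph{bad} if a sphere of $\PP$ of radius greater than $Ts/2$ meets $B(z,2nRs)$. Suppose that $z$ is not bad. A sphere of $\PP_g$ meeting $B(0,nR)$ is the image under $h^{-1}$ of a sphere of $(\PP-z)/s$ meeting $B(0,2nR)$. The latter has radius at most $T/2$, so the former has radius at most $T$. Moreover, $\Lambda_g\subset B(0,2nR)$ would force $\diam\Lambda\le6nRs$, which is false when $sT$ is small. Hence $g$ is tame. Applying Lemma \ref{basic} to $h^{-1}$ gives
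$$\int_MN\big(\PP,\,z+kQ_{s(R-1)},\,(1-R^{-1})s^{-2}\big)\,dk\le F_R(n_za_sh).$$
If $z$ is bad, the left-hand side is $O(R^n)$ by Proposition \ref{universal}. By Corollary \ref{bigspheres} and the choice of $T$, the bad points in the support of $\phi$ have measure
$$O\big(Rs\,(Ts)^{n-1-\delta}\big)=O(R^{-1}s^{n-\delta}).$$
This proves (\ref{down}).
\end{proof}

\subsection{Proofs of Theorems \ref{A} and \ref{B}}
For $0<\tau<\tau_0$, choose smooth functions $\phi^\pm$, with values in $[0,1]$ and $C^\ell$-norms $O(\tau^{-\ell})$, such that:
\begin{itemize}
\item $\phi^-$ vanishes within distance $\tau/2$ of $\R^n-U$, and equals $1$ on $U-\partial_\tau U$;
\item $\phi^+$ equals $1$ within distance $\tau/2$ of $U$, and is supported within distance $\tau$ of $U$.
\end{itemize}
Then $\omega(\phi^\pm)=\omega(U)+O(\omega(\partial_\tau U))$. We assume that $\lambda^{1/2}$ is larger than a sufficiently large multiple of both $T$ and $R/\tau$.

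For the lower bound, define $s$ by $(1+R^{-1})s^{-2}=\lambda$. Combine Lemma \ref{cubes}(1), for $L=s(R+1)$, with (\ref{up}) and (\ref{I}). We obtain
\begin{equation}\label{lower}
\lambda^{-\delta/2}N_U(\lambda)\ge\big(1-O(R^{-1})\big)c_R\,\omega(\phi^-)-O\big(R^D\tau^{-\ell}\lambda^{-\eta_0/2}\big).
\end{equation}

For the upper bound, define $s$ by $\big(1-(1+C_2)R^{-1}\big)s^{-2}=\lambda$. Combine Lemma \ref{cubes}(2), for $L=s(R-1)$ and $b=s\sqrt R$, with (\ref{down}) and (\ref{I}). We obtain
\begin{equation}\label{upper}
\lambda^{-\delta/2}N_U(\lambda)\le\big(1+O(R^{-1/2})\big)c_R\,\omega(\phi^+)+O(R^{-1})+O\big(R^D\tau^{-\ell}\lambda^{-\eta_0/2}\big).
\end{equation}
The same number $c_R$ occurs in both inequalities, and it does not depend on $U$.

\medskip\noindent
\emph{Existence of the constant.} Since $\delta>n-1$, there is an admissible ball $U_0$ with $\omega(U_0)>0$ and $\omega(\partial U_0)=0$. Let $\underline c$ and $\overline c$ be the lower and upper limits of $\lambda^{-\delta/2}N_{U_0}(\lambda)/\omega(U_0)$. Letting $\lambda\to\infty$ and then $\tau\to0$ in (\ref{lower}) and (\ref{upper}), we see that
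$$\big(1-O(R^{-1})\big)c_R\le\underline c\le\overline c\le\big(1+O(R^{-1/2})\big)c_R+O(R^{-1})$$
for all large $R$. The right-hand inequality, for a single $R$, shows that $\overline c$ is finite. The left-hand inequality then shows that $c_R$ is bounded. Letting $R\to\infty$, we conclude that $\underline c=\overline c=:c$, and that
\begin{equation}\label{cR}
c_R=c+O(R^{-1/2}).
\end{equation}

\medskip\noindent
\emph{The remainder.} Return to an arbitrary admissible $U$. Inserting (\ref{cR}) into (\ref{lower}) and (\ref{upper}) gives
$$\big|\lambda^{-\delta/2}N_U(\lambda)-c\,\omega(U)\big|\lesssim R^{-1/2}+\omega(\partial_\tau U)+R^D\tau^{-\ell}\lambda^{-\eta_0/2}.$$
Take $R=\lambda^{2\kappa}$ and $\tau=\lambda^{-\kappa}$. If $\kappa>0$ is small enough, depending only on $\Gamma$, then our assumptions on $\lambda$ hold for all large $\lambda$, and the last term is at most $\lambda^{-\kappa}$. This proves Theorem \ref{B}. Since $\omega(\partial_\tau U)\to\omega(\partial U)$ as $\tau\to0$, it also proves the limit formula in Theorem \ref{A}.

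\medskip\noindent
\emph{Positivity.} By Lemma \ref{gap}, $\Lambda$ is not a countable union of spheres. So we may choose $g_0\in G$ such that $g_0(\infty)$ lies in $\Lambda$ but on no sphere of $\PP$. Every bounded open set is then admissible for $\PP_{g_0}$. Take a compactly supported Lipschitz function with $\|u\|>0$ for this packing. Replacing $g_0$ by a suitable $g_0a_t$, which rescales $\PP_{g_0}$, we may assume that $\EE(u)<\frac12\|u\|^2$.

The spheres of $\PP_{g_0}$ meeting a fixed ball have bounded radii. By (\ref{near}) and Lemma \ref{basic}(4), there are $R_1$ and $\epsilon_1\in(0,1)$ such that
$$N(\PP_g,B(0,R_1),1)\ge1\qquad\text{for all }g\in\Gamma g_0\OO_{2\epsilon_1}M.$$
Apply Proposition \ref{average}, with $\epsilon=\epsilon_1$, to the indicator function of $\Gamma g_0\OO_{\epsilon_1}M$. Take $\phi\in C_c^\infty(U_0)$ non-negative with $\omega(\phi)>0$. Since $A>0$, for all small $s$ the set of points $z\in\operatorname{supp}\phi$ with
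$$N\big(\PP,B(z,R_1s),s^{-2}\big)\ge1$$
has measure $\gtrsim s^{n-\delta}$. It therefore contains a $2R_1s$-separated subset of cardinality $\gtrsim s^{-\delta}$. Lemma \ref{basic}(2) gives $N_{U_0}(s^{-2})\gtrsim s^{-\delta}$, so $c>0$.

\medskip\noindent
\emph{M\"obius invariance.} Left multiplication by $g\in G$ identifies $\Gamma\backslash G$ with $g\Gamma g^{-1}\backslash G$. It preserves Haar measure and commutes with right multiplication. It carries the function $F_R$ for $\PP$ to the function $F_R$ for $g\PP$. It also carries $m^+$ to the Burger--Roblin measure built from the transported measure $\omega$. The normalization of $m^-$ is determined by Theorem \ref{mixing}, so $m^-$ is transported as well. Hence $c_R$ is unchanged, and so is $c$ by (\ref{cR}). This completes the proof of Theorem \ref{A}. \qed

\section{Equidistribution}

In this section, we deduce Theorem \ref{C} from a version of Weyl's law with a potential. Fix an admissible $U$ with $\omega(\partial U)=0$. For a continuous function $q:\overline U\to\R$, let $N_q(\lambda)$ be the number of negative eigenvalues of $H_U-\lambda q$. Let $S_q(\lambda)$ be the sum of their absolute values.

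\begin{lem}\label{potential}
As $\lambda\to\infty$, we have
$$\lambda^{-\delta/2}N_q(\lambda)\to c\int_Uq_+^{\delta/2}\,d\omega\qquad\text{and}\qquad\lambda^{-1-\delta/2}S_q(\lambda)\to\frac{c}{1+\delta/2}\int_Uq_+^{1+\delta/2}\,d\omega.$$
\end{lem}

\begin{proof}
Choose a grid of small open cubes, and consider the finitely many cubes $W_j$ whose closures meet $\overline U$. Let $W_j'\supset\overline{W_j}$ be slightly larger concentric cubes. All but countably many members of a family of parallel hyperplanes are $\omega$-null. So we may assume that all these cubes have $\omega$-null boundary.

The proofs of parts (2) and (3) of Lemma \ref{basic} are unaffected by a potential. They give
$$\sum_jN_{U\cap W_j}\Big(\lambda\inf_{U\cap W_j}q\Big)\le N_q(\lambda)\le\sum_jN_{U\cap W_j'}\Big(\lambda\sup_{U\cap W'_j}q+E\Big),$$
where $E$ is independent of $\lambda$, and terms with an empty domain are omitted. Apply Theorem \ref{A} to each term. Then shrink $W_j'$ to $W_j$, and let the mesh tend to $0$. This proves the first limit.

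For the second, notice that
$$S_q(\lambda)=\lambda\int_0^\infty N_{q-v}(\lambda)\,dv.$$
The integrand vanishes for $v>\sup q$, and is $O(\lambda^{\delta/2})$ uniformly in $v$. The claim follows by dominated convergence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
We may assume that $f$ is real-valued. Put $\Sigma(\lambda)=\sum_{\lambda_j<\lambda}\int f|u_j|^2dm$. For any finite orthonormal family in the domain of $H_U$, the sum of the expectation values of $\lambda q-H_U$ is at most $S_q(\lambda)$. Apply this to $q=1+tf$ and the family $\{u_j\mid\lambda_j<\lambda\}$. We get
$$S_1(\lambda)+t\lambda\,\Sigma(\lambda)\le S_{1+tf}(\lambda)\qquad(t\in\R).$$
By Lemma \ref{potential},
$$\limsup_{\lambda\to\infty}\ t\lambda^{-\delta/2}\Sigma(\lambda)\le\frac c{1+\delta/2}\int_U\Big((1+tf)_+^{1+\delta/2}-1\Big)d\omega=t\,c\int_Uf\,d\omega+O(t^2).$$
Divide by $|t|$, and let $t\to0$ from each side.
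\end{proof}

\section{Applications}

It remains to check that the boundary term in Theorem \ref{B} is harmless in the situations described in the introduction.

\begin{proof}[Proof of Corollary \ref{whole}]
Let $U$ be a ball containing $\Lambda$. Then $\omega(\partial_\tau U)=0$ for small $\tau$, so Theorem \ref{B} gives the first statement with $\eta=\min\{\kappa,\delta/4\}$. For $\operatorname{Re}w>\delta/2$, integration by parts shows that $\zeta(w)$ differs by an entire function from
$$w\int_1^\infty N(\lambda)\lambda^{-w-1}\,d\lambda=\frac{c\,\omega(\Lambda)\,w}{w-\delta/2}+w\int_1^\infty\big(N(\lambda)-c\,\omega(\Lambda)\lambda^{\delta/2}\big)\lambda^{-w-1}\,d\lambda.$$
The last integral is holomorphic for $\operatorname{Re}w>\delta/2-\eta$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{apollo}]
The three discs belong to a unique Apollonian packing $\PP$. Any two such packings are M\"obius equivalent. They are Kleinian, and all their cusps have rank one, see \cite{KO}. By Sullivan's results \cite{S2}, we may take $\omega=\mathcal H^\delta|_\Lambda$, and we have $\omega(B(x,\tau))\lesssim\tau^\delta$ on bounded sets. This choice of $\omega$ obeys the transformation rule in Theorem \ref{A}, so the constant $c_0=c$ is the same for all gaskets.

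Let $U$ be the open disc bounded by the circle through the three vertices. It is admissible, and $\Lambda\cap U$ is $K$ with its vertices removed. Thus $H_U$ is the Laplacian on $K$ with Dirichlet conditions at the vertices.

Apart from the vertices, $\partial U$ lies inside the three discs, and it meets their boundaries orthogonally. Hence $\Lambda\cap\partial_\tau U$ lies within distance $O(\tau)$ of the vertices, and $\omega(\partial_\tau U)=O(\tau^\delta)$. Since $\delta>1$, Theorem \ref{B} gives the result with $\eta=\kappa$.
\end{proof}

\end{document}
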